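\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{propo}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{parraf}[thm]{}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{thm}

\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\D}{\mathbf D}
\newcommand{\R}{\mathbf R}
\newcommand{\LD}{\mathbf L}
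\newcommand{\lto}{\longrightarrow}
\newcommand{\et}{\text{\rm \'et}}
\DeclareMathOperator{\h}{H}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{S}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\shom}{\CH\mathit{om}}
\DeclareMathOperator{\sext}{\CE\mathit{xt}}

\begin{document}

\title[Lefschetz theorems and ample normal bundles]{Lefschetz theorems for subvarieties with ample normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $Y$ be a local complete intersection of dimension $d$ with ample normal bundle in a smooth projective variety $X$ of dimension $n$, in characteristic zero. We show that the formal completion of $X$ along $Y$ and the system of Zariski neighborhoods of $Y$ have the same cohomology in degrees at most $2d-n$. It follows that $Y$ is G3 in $X$ if $2d\ge n$, which answers a question of Hartshorne. If $2d>n$, every formal vector bundle along $Y$ is algebraizable. We deduce a connectedness theorem for intersections, and theorems of Barth type for cohomology, fundamental groups and Picard groups. No homogeneity of $X$ and no hypothesis on $X\smallsetminus Y$ is required.
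\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The purpose of this article is to prove the Lefschetz theorems of Grothendieck and of Barth for a subvariety of an arbitrary smooth projective variety, assuming only that its normal bundle is ample. Let $X$ be a smooth connected projective variety of dimension $n$ over an algebraically closed field of characteristic zero. Let $Y\subset X$ be a local complete intersection of dimension $d\ge1$ with ample normal bundle, and let $X_{/Y}$ be the formal completion.

Hironaka and Matsumura \cite{HM} call $Y$ \emph{G3 in $X$} if every formal rational function on $X_{/Y}$ is a rational function on $X$. They call it \emph{G2} if the formal rational functions form a finite extension of the function field of $X$. Hartshorne \cite{H1} proved that a connected $Y$ with ample normal bundle is G2. It need not be G3, as one sees by dividing a projective space by a finite group that moves a linear subspace off itself. This construction requires $2d<n$. The question whether $Y$ is always G3 when $2d\ge n$ goes back to Hartshorne's study of ample subvarieties \cite[Chapters III and V]{H2}; see \cite{Ba} for an account of the subject. It is closely tied to the connectedness questions raised by Fulton and Hansen \cite{FH}, \cite{FL}.

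For $X=\PP^n$ the picture is complete. The theorems of Barth \cite{B}, Barth and Larsen \cite{BL} and Ogus \cite{Og} compare the topology of $Y$ and $\PP^n$ in degrees up to $2d-n$, and Faltings \cite{F1} proved algebraization theorems for formal vector bundles. Sommese \cite{S} and Faltings \cite{F2} extended this theory to homogeneous spaces, where $Y$ can be moved by the group.

On a general $X$ much less has been available. Divisors are covered by the methods of Grothendieck \cite{SGA2}; see also Ravindra and Srinivas \cite{RS}. In higher codimension, Ottem \cite{Ot} obtains Lefschetz theorems by adding a global hypothesis, namely that $X\smallsetminus Y$ has the least possible cohomological dimension. From the normal bundle alone, Napier and Ramachandran \cite{NR} showed that the image of $\pi_1(Y)$ in $\pi_1(X)$ has finite index. Like the property G2, this leaves a finite ambiguity. We remove it in the optimal range, and obtain the corresponding statements in higher degrees.

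\vspace{10pt}

The paper is organized as follows. Section \ref{sec1} collects the facts on completions that we need. The main ones are Greenlees--May duality \cite{GM}, in the form given by Alonso, Jerem\'{\i}as and Lipman \cite{AJL}, and Hartshorne's finiteness theorem for formal cohomology.

Section \ref{sec2} contains the main tool. Derived completion along a subscheme $Z$ does not commute with direct limits, so it is hard to control on a quasi-coherent complex $K$. Theorem \ref{approx} says that, in a range of degrees, its global cohomology can nevertheless be computed on the coherent subcomplexes of $K$. The hypotheses are that $Z$ has nef normal bundle and that the twists of $K$ have finite-dimensional cohomology in low degrees.

In Section \ref{sec3} we apply this to a quasi-coherent complex that represents a formal vector bundle. Put $r=2d-n$ and let $U$ range over the Zariski neighborhoods of $Y$. We prove:
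\begin{itemize}
\item \textbf{comparison} (Theorem \ref{comparison}): for a vector bundle $\CF$ defined near $Y$, the map
\[
\varinjlim_U \h^i(U,\CF)\lto \h^i(X_{/Y},\CF_{/Y})
\]
is bijective for $i\le r$ and injective for $i=r+1$;
\item \textbf{algebraization} (Theorem \ref{leff}): if $r\ge1$, every vector bundle on $X_{/Y}$ extends to some $U$.
\end{itemize}

Section \ref{sec4} treats formal rational functions. Theorem \ref{g3} states that $Y$ is G3 in $X$ as soon as $2d\ge n$. Corollary \ref{fh} states that two connected subvarieties with ample normal bundles have connected intersection if their dimensions add up to more than $n$.

Section \ref{sec5} gives the consequences over $\CC$. The restriction $\h^i(X,\QQ)\to\h^i(Y,\QQ)$ is surjective for $i\le r$. For $i\le r+1$ its kernel consists of the classes supported on closed algebraic subsets disjoint from $Y$ (Theorem \ref{barth}). Such a kernel is unavoidable, because $X$ can be blown up away from $Y$. Finally, let $X^\circ$ be the complement of the prime divisors that do not meet $Y$. Then $\pi_1^{\et}(Y)\cong\pi_1^{\et}(X^\circ)$ if $r\ge1$, and $\Pic(X^\circ)\cong\Pic(Y)$ if $r\ge2$ and $Y$ is smooth (Propositions \ref{pi1} and \ref{pic}).

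\section{Preliminaries on completions}\label{sec1}

Throughout, $k$ is an algebraically closed field of characteristic zero, $X$ is a smooth connected projective $k$-variety of dimension $n$, and $\CO_X(1)$ is a very ample line bundle. An \emph{lci subscheme} is a nonempty closed subscheme $Z\ne X$ of pure dimension whose ideal $\CI_Z$ is locally generated by a regular sequence. Its normal bundle is $N_Z=(\CI_Z/\CI_Z^2)^\vee$. We write $\D(X)$ for the derived category of all $\CO_X$-modules, and all $\ext$ groups are computed there. The cohomology sheaves of a complex $K$ are denoted by $\CH^i(K)$ and its hypercohomology by $\h^i(X,K)$.

\begin{parraf}\label{formal}
Let $Z\subset X$ be a closed subscheme. We denote by $X_{/Z}$ the formal completion, and by $\CG_{/Z}$ the completion of a coherent module $\CG$. Modules on $X_{/Z}$ are regarded as $\CO_X$-modules by direct image. A vector bundle on $X_{/Z}$ is then a flat $\CO_X$-module. The local rings of $X_{/Z}$ are regular, and faithfully flat over those of $X$.

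We write $\Rat(X)$ for the function field of $X$. The ring $\Rat(X_{/Z})$ of \emph{formal rational functions} is the ring of global sections of the sheaf of total quotient rings of $\CO_{X_{/Z}}$. We use two classical facts.
\begin{enumerate}
\item If $Z$ is nonempty and connected, $\Rat(X_{/Z})$ is a field containing $\Rat(X)$ (\cite{HM}, \cite[Chapter 9]{Ba}).
\item If moreover $Z$ is lci of positive dimension and $N_Z$ is ample, this field extension is finite \cite[\S6]{H1}.
\end{enumerate}
We say that $Z$ is \emph{G3 in $X$} if $\Rat(X_{/Z})=\Rat(X)$.
\end{parraf}

\begin{parraf}\label{gm}
For a quasi-coherent module $\CG$ put $\Lambda_Z\CG=\varprojlim_m\CG/\CI_Z^m\CG$, and extend $\Lambda_Z$ termwise to complexes. It has a left derived functor $\LD\Lambda_Z$ with values in $\D(X)$, computed by flat quasi-coherent resolutions \cite{AJL}. The natural map $\LD\Lambda_ZK\to\Lambda_ZK$ is therefore an isomorphism if $K$ is a bounded complex of flat quasi-coherent modules. It is also an isomorphism if $K$ is a bounded complex of coherent modules, since such a complex has a resolution by vector bundles and completion is exact on coherent modules. In the second case $\CH^i(\Lambda_ZK)=\CH^i(K)_{/Z}$.

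\emph{Greenlees--May duality} \cite[Theorem 0.3]{AJL} is an isomorphism
\[
\LD\Lambda_ZK\cong\R\shom(\R\varGamma_Z\CO_X,K),
\]
functorial in the complex $K$ with quasi-coherent cohomology. Here $\R\varGamma_Z$ denotes local cohomology with supports in $Z$.
\end{parraf}

\begin{parraf}\label{loccoh}
Assume that $Z$ is lci of codimension $c$. Then $\CI_Z^m/\CI_Z^{m+1}=\Sym^m(N_Z^\vee)$, and $\sext^j(\CO_X/\CI_Z^m,\CO_X)=0$ for $j\ne c$. Put
\[
\CT_m=\sext^c(\CO_X/\CI_Z^m,\CO_X),\qquad \CT_Z=\varinjlim_m\CT_m,
\]
so that $\R\varGamma_Z\CO_X=\CT_Z[-c]$. In characteristic zero the dual of $\Sym^m(N_Z^\vee)$ is $\Sym^mN_Z$. Hence there are exact sequences
\begin{equation}\label{filtration}
0\to\CT_m\to\CT_{m+1}\to\Sym^mN_Z\otimes\det N_Z\to0\qquad(m\ge0).
\end{equation}
By \ref{gm} and adjunction, for every flat $\CO_X$-module $\CE$ we have isomorphisms, functorial in $K$,
\begin{equation}\label{duality}
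\ext^i(\CE,\LD\Lambda_ZK)\cong\ext^{i+c}(\CE\otimes\CT_Z,K).
\end{equation}
\end{parraf}

The next result is due to Hartshorne \cite{H1}. We recall the short proof.

\begin{propo}\label{finite}
Let $Y$ be an lci subscheme of dimension $d$ with ample normal bundle, and let $\CF$ be a vector bundle on $X_{/Y}$. Then $\h^i(X_{/Y},\CF)$ is finite-dimensional for $i<d$.
\end{propo}

\begin{proof}
Let $i<d$. By Serre duality on $Y$, the space $\h^i(Y,\Sym^m(N_Y^\vee)\otimes\CF|_Y)$ is dual to $\h^{d-i}(Y,\Sym^mN_Y\otimes\CF|_Y^\vee\otimes\omega_Y)$, which vanishes for $m\gg0$ by ampleness. So the transition maps of the system $\h^i(X,\CF/\CI_Y^m\CF)$ are eventually injective. In every degree this system consists of finite-dimensional spaces, hence satisfies the Mittag-Leffler condition. Its limit is therefore $\h^i(X_{/Y},\CF)$ \cite[\textbf{0}.13.3.1]{EGA}.
\end{proof}

\begin{parraf}\label{ss}
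We shall use twice the following standard fact. Consider a morphism of convergent spectral sequences whose terms $E_1^{p,q}$ vanish for $p<0$ and for $q<q_0$. If it is bijective on $E_1^{p,q}$ for $p+q<e$ and injective for $p+q=e$, then the map on abutments is bijective in degrees $<e$ and injective in degree $e$. Indeed, the hypothesis passes from each page to the next, and the filtrations on the abutments are finite.
\end{parraf}

\section{Approximation by coherent complexes}\label{sec2}

Recall that a coherent module $\CG$ is \emph{$\rho$-regular} if $\h^i(X,\CG(\rho-i))=0$ for all $i>0$. By Mumford's theorem \cite[\S1.8]{L}, $\CG(\rho)$ is then globally generated, and for each $s\ge0$ the module $\CG$ is $(\rho+s)$-regular and the map
\[
\h^0(X,\CG(\rho))\otimes\h^0(X,\CO_X(s))\lto\h^0(X,\CG(\rho+s))
\]
is surjective.

\begin{defn}
A quasi-coherent module is \emph{uniformly regular} if, for some integer $\rho$, it is a filtered direct limit of $\rho$-regular coherent modules.
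\end{defn}

\begin{lem}\label{resolution}
A uniformly regular module $\CM$ has a resolution
\[
\cdots\to W_1\otimes_k\CO_X(-a_1)\to W_0\otimes_k\CO_X(-a_0)\to\CM\to0,
\]
where the $a_p$ are integers and the $W_p$ are vector spaces, possibly of infinite dimension.
\end{lem}

\begin{proof}
Fix $s\ge0$ such that $\CO_X$ is $s$-regular. A $\rho$-regular coherent module $\CG$ fits in a functorial exact sequence
\[
0\to\CG'\to\h^0(X,\CG(\rho))\otimes_k\CO_X(-\rho)\to\CG\to0.
\]
We claim that $\CG'$ is $(\rho+s+1)$-regular. We have $\h^1(X,\CG'(\rho+s))=0$, by the surjectivity recalled above and the vanishing of $\h^1(X,\CO_X(s))$. For $i\ge2$, the group $\h^i(X,\CG'(\rho+s+1-i))$ lies in an exact sequence between $\h^{i-1}(X,\CG(\rho+s+1-i))$ and a sum of copies of $\h^i(X,\CO_X(s+1-i))$. Both vanish, and the claim follows.

Global sections commute with filtered direct limits. Passing to the limit, we get a surjection $\h^0(X,\CM(\rho))\otimes_k\CO_X(-\rho)\to\CM$ with uniformly regular kernel. Now iterate.
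\end{proof}

\begin{lem}\label{nef}
Let $Z$ be an lci subscheme with nef normal bundle, and let $\CE$ be a vector bundle on $X$ or on $X_{/Z}$. Then $\CE\otimes\CT_Z$ is uniformly regular.
\end{lem}

\begin{proof}
This module is the union of the coherent modules $\CE\otimes\CT_m$. By (\ref{filtration}) these are successive extensions of the modules $\Sym^mN_Z\otimes\CG$, where $\CG=\det N_Z\otimes\CE|_Z$. It suffices to find $b_0$ such that
\[
\h^i(Z,\Sym^mN_Z\otimes\CG(b))=0\qquad\text{for all } i>0,\ m\ge0,\ b\ge b_0,
\]
because all the $\CE\otimes\CT_m$ are then $(b_0+n)$-regular.

Let $\pi\colon P\to Z$ be the bundle of rank one quotients of $N_Z$. The line bundles $\CO_P(1)$ and $\pi^*\CO_Z(1)$ are nef, and their product $A$ is ample. Fujita's vanishing theorem \cite[Theorem 1.4.35]{L} gives $t\ge0$ such that $\pi^*\CG\otimes A^{t}\otimes B$ has no higher cohomology for every nef line bundle $B$ on $P$. This is the required vanishing for $m\ge t$ and $b\ge t$. The finitely many $m<t$ are covered by Serre's vanishing theorem.
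\end{proof}

\begin{parraf}
Let $K$ be a bounded complex of quasi-coherent modules. A \emph{coherent subcomplex} of $K$ is a subcomplex with coherent terms. Given coherent submodules $\CG^j\subset K^j$, the modules $\CG^j+\partial\CG^{j-1}$ form one. Hence $K$ is the filtered union of its coherent subcomplexes. The symbol $\varinjlim_C$ will always refer to this system.

We say that $K$ is \emph{finite below $e$} if $\h^i(X,K(a))$ is finite-dimensional for all $i<e$ and all $a\in\ZZ$.
\end{parraf}

\begin{propo}\label{extlimit}
Let $\CM$ be uniformly regular, and let $K$ be a bounded complex of quasi-coherent modules which is finite below $e$. Then
\[
\varinjlim_C\ext^j(\CM,C)\lto\ext^j(\CM,K)
\]
is bijective for $j<e$ and injective for $j=e$.
\end{propo}

\begin{proof}
The resolution of Lemma \ref{resolution} gives a spectral sequence
\[
E_1^{p,q}=\Hom_k\bigl(W_p,\h^q(X,K(a_p))\bigr)\Longrightarrow\ext^{p+q}(\CM,K),
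\]
and one for each $C$, compatibly with inclusions. They all vanish for $p<0$ and for $q$ less than the lowest degree of $K$. We compare the direct limit of the spectral sequences of the $C$ with that of $K$.

Fix $p$ and $q$. Put $H_C=\h^q(X,C(a_p))$ and $H=\h^q(X,K(a_p))$. Each $H_C$ is finite-dimensional, and $H=\varinjlim_CH_C$. Consider
\[
\theta\colon\varinjlim_C\Hom_k(W_p,H_C)\lto\Hom_k(W_p,H).
\]
The kernel of $H_C\to H$ is finite-dimensional, so it maps to zero in $H_{C'}$ for some $C'\supset C$. Thus $\theta$ is always injective. If $q<e$, then $H$ is finite-dimensional, so $H_C\to H$ is surjective for some $C$. In that case $\theta$ is bijective. Since $p\ge0$, the hypothesis of \ref{ss} is satisfied.
\end{proof}

\begin{thm}[Approximation]\label{approx}
Let $Z$ be an lci subscheme of codimension $c$ with nef normal bundle, and let $\CE$ be a vector bundle on $X$ or on $X_{/Z}$. Let $K$ be a bounded complex of quasi-coherent modules which is finite below $e$. Then
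\[
\varinjlim_C\ext^i(\CE,\Lambda_ZC)\lto\ext^i(\CE,\LD\Lambda_ZK)
\]
is bijective for $i<e-c$ and injective for $i=e-c$.
\end{thm}

\begin{proof}
We have $\Lambda_ZC\cong\LD\Lambda_ZC$ by \ref{gm}. Under (\ref{duality}) the map becomes that of Proposition \ref{extlimit}, with $j=i+c$ and $\CM=\CE\otimes\CT_Z$. This module is uniformly regular by Lemma \ref{nef}.
\end{proof}

\section{Comparison and algebraization}\label{sec3}

From now on, $Y$ is an lci subscheme of dimension $d\ge1$ with ample normal bundle. We do not assume that it is connected. We put
\[
r=2d-n=d-\operatorname{codim}Y,
\]
and $U$ ranges over the Zariski open subsets of $X$ that contain $Y$.

\begin{parraf}\label{cech}
Fix a finite affine open covering $(V_s)_{s\in S}$ of $X$, with $S$ totally ordered. For a nonempty $\sigma\subset S$ put $V_\sigma=\bigcap_{s\in\sigma}V_s=\spec(A_\sigma)$. Let $\widehat A_\sigma$ be the completion of $A_\sigma$ along $Y$, and let
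\[
g_\sigma\colon\spec(\widehat A_\sigma)\lto X
\]
be the natural morphism of ordinary schemes. It is flat and affine. It sends all closed points into $Y$, so it factors through every $U$.

Let $\CF$ be a vector bundle on $X_{/Y}$. Then $F_\sigma=\Gamma(V_\sigma,\CF)$ is a finite projective $\widehat A_\sigma$-module. We define a complex $K(\CF)$ of $\CO_X$-modules by
\[
K(\CF)^p=\bigoplus_{|\sigma|=p+1}g_{\sigma*}\widetilde{F_\sigma}.
\]
Its differential is the alternating sum of the maps induced by the restrictions $F_\sigma\to F_\tau$, for $\sigma\subset\tau$. It is a bounded complex of flat quasi-coherent modules, in degrees $\ge0$. In particular $\LD\Lambda_ZK(\CF)\cong\Lambda_ZK(\CF)$ for every closed subscheme $Z$.
\end{parraf}

\begin{lem}\label{model}
Let $\CF$ be a vector bundle on $X_{/Y}$.
\begin{enumerate}
\item The complex $\Lambda_YK(\CF)$ is the \v Cech resolution of $\CF$.
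\item For all $U$, $i$ and $a$, the map $K(\CF)\to\Lambda_YK(\CF)$ induces an isomorphism
\[
\h^i(U,K(\CF)(a))\cong\h^i(X_{/Y},\CF(a)).
\]
In particular, $K(\CF)$ is finite below $d$.
\item For every closed subscheme $Z\subset X$,
\[
\h^0\bigl(X,\Lambda_ZK(\CO_{X_{/Y}})\bigr)=\h^0\bigl(X_{/Y\cap Z},\CO_{X_{/Y\cap Z}}\bigr).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) The reduction of $g_{\sigma*}\widetilde{F_\sigma}$ modulo $\CI_Y^m$ is the direct image of $(\CF/\CI_Y^m\CF)|_{V_\sigma}$. Direct images commute with inverse limits, so $\Lambda_Yg_{\sigma*}\widetilde{F_\sigma}$ is the direct image of $\CF|_{V_\sigma}$.

(2) The morphism $g_\sigma$ is an affine morphism from an affine scheme to $U$. Hence $(g_{\sigma*}\widetilde{F_\sigma})(a)$ has no higher cohomology on $U$, and its module of sections on $U$ is $\Gamma(V_\sigma,\CF(a))$. So the left side is the cohomology of the \v Cech complex of $\CF(a)$. This complex also computes the right side, because coherent modules on noetherian affine formal schemes are acyclic. For the last assertion take $U=X$ and apply Proposition \ref{finite}.

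(3) The global sections of $\Lambda_Zg_{\sigma*}\CO$ form the completion of $\widehat A_\sigma$ along $Z$. This is the completion of $A_\sigma$ along $Y\cap Z$. Since the complex lies in degrees $\ge0$, its $\h^0$ is the kernel of the first differential on global sections, and we conclude by the sheaf property.
\end{proof}

\begin{thm}[Comparison]\label{comparison}
Let $\CF$ be a vector bundle on a Zariski neighborhood of $Y$. The natural map
\[
\varinjlim_U\h^i(U,\CF)\lto\h^i(X_{/Y},\CF_{/Y})
\]
is bijective for $i\le r$ and injective for $i=r+1$.
\end{thm}

\begin{proof}
Extend $\CF$ to a coherent module on $X$. Let $Q$ be the cone of the natural map $\CF\to K(\CF_{/Y})$. By Lemma \ref{model}(2) and the long exact sequence, it suffices to prove that
\begin{equation}\label{goal}
\varinjlim_U\h^i(U,Q)=0\qquad\text{for } i\le r.
\end{equation}

The complex $Q$ is finite below $d$ by Lemma \ref{model}(2), and $\LD\Lambda_YQ=0$ by Lemma \ref{model}(1). Apply Theorem \ref{approx} to $Q$, with $Z=Y$, $e=d$ and $\CE=\CO_X(-a)$. We obtain
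\begin{equation}\label{vanishing}
\varinjlim_C\h^i\bigl(X,(\Lambda_YC)(a)\bigr)=0\qquad\text{for } i\le r \text{ and } a\in\ZZ,
\end{equation}
where $C$ ranges over the coherent subcomplexes of $Q$.

Fix $C$ and $j\le r$. We claim that there are $C'\supset C$ and $U$ such that $\CH^j(C)\to\CH^j(C')$ is zero on $U$. Choose $a$ so large that every cohomology sheaf of $C(a)$ is globally generated and has no higher cohomology. Then the edge map
\[
\h^j(X,C(a))\lto\h^0(X,\CH^j(C)(a))
\]
is bijective. Its source is finite-dimensional, so by (\ref{vanishing}) it maps to zero in $\h^j(X,(\Lambda_YC')(a))$ for some $C'\supset C$. By naturality of the edge maps, every global section of $\CH^j(C)(a)$ maps to zero in
\[
\CH^j(\Lambda_YC')(a)=\CH^j(C')_{/Y}(a).
\]
A section of a coherent module whose completion is zero vanishes on a neighborhood of $Y$. Finitely many global sections generate $\CH^j(C)(a)$, so the claim follows.

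Cohomology on the noetherian space $U$ commutes with filtered direct limits. Hence the claim gives, for all $p$ and all $j\le r$,
\[
\varinjlim_U\h^p(U,\CH^j(Q))=\varinjlim_{U,\,C}\h^p(U,\CH^j(C))=0.
\]
Now (\ref{goal}) follows from the hypercohomology spectral sequence.
\end{proof}

\begin{cor}\label{lef}
If $2d\ge n$, then $Y$ is connected, and for vector bundles $\CF$, $\CG$ defined near $Y$ we have
\[
\varinjlim_U\Hom_U(\CF|_U,\CG|_U)\cong\Hom_{X_{/Y}}(\CF_{/Y},\CG_{/Y}).
\]
\end{cor}

\begin{proof}
Take $i=0$ in Theorem \ref{comparison}. For the trivial bundle it shows that $\h^0(X_{/Y},\CO_{X_{/Y}})$ is a subring of $\Rat(X)$, so it has no nontrivial idempotents.
\end{proof}

\begin{thm}[Algebraization]\label{leff}
If $2d>n$, every vector bundle $\CE$ on $X_{/Y}$ is the completion of a vector bundle on a Zariski neighborhood of $Y$.
\end{thm}

\begin{proof}
By Lemma \ref{model}(1) we have a quasi-isomorphism $\CE\to\Lambda_YK(\CE)$. Apply Theorem \ref{approx} to $K(\CE)$, with $Z=Y$, $e=d$ and $i=0<r$. It shows that this morphism factors in $\D(X)$ as
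\[
\CE\lto\Lambda_YC\lto\Lambda_YK(\CE)
\]
for some coherent subcomplex $C\subset K(\CE)$. Taking $\CH^0$, we see that the $\CO_{X_{/Y}}$-linear map $\CH^0(C)_{/Y}\to\CE$ induced by the second arrow is surjective.

The coherent module $\CH^0(C)$ is a quotient of a vector bundle $\CF_0$ on $X$. So $\CE$ is a quotient of $(\CF_0)_{/Y}$. The kernel is again a vector bundle on $X_{/Y}$, and the same argument applies to it. We obtain a presentation
\[
(\CF_1)_{/Y}\xrightarrow{\ \varphi\ }(\CF_0)_{/Y}\lto\CE\lto0,
\]
with $\CF_1$ a vector bundle on $X$. By Corollary \ref{lef}, $\varphi$ is the completion of a morphism defined on some $U$. The cokernel of that morphism is a coherent module with completion $\CE$. By faithful flatness it is locally free at the points of $Y$, hence on a neighborhood of $Y$.
\end{proof}

\begin{rem}
Corollary \ref{lef} and Theorem \ref{leff} are Grothendieck's conditions $\mathrm{Lef}$ and $\mathrm{Leff}$ \cite[Expos\'e X]{SGA2}, in the form that allows $U$ to shrink. One cannot dispense with shrinking. If $E$ is a prime divisor disjoint from $Y$, the section $1$ of $\CO_X(-E)_{/Y}$ does not extend to $X$.
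\end{rem}

\section{Formal rational functions and connectedness}\label{sec4}

\begin{thm}\label{g3}
Let $Y\subset X$ be an lci subscheme with ample normal bundle. If $2\dim Y\ge\dim X$, then $Y$ is G3 in $X$.
\end{thm}

\begin{proof}
By Corollary \ref{lef}, $Y$ is connected. Let $\xi\in\Rat(X_{/Y})$. By \ref{formal}(2) it satisfies an equation
\[
\xi^m+f_1\xi^{m-1}+\dots+f_m=0,\qquad f_j\in\Rat(X).
\]
Choose an effective divisor $E$ on $X$ such that all the $f_j$ are sections of $\CO_X(E)$. Let $y\in Y$, and let $s$ be a local equation of $E$ at $y$. Then $s\xi$ is integral over $\CO_{X,y}$, and it lies in the fraction field of the regular local ring $\CO_{X_{/Y},y}$. Hence it lies in that ring. Thus $\xi$ is a global section of $\CO_X(E)_{/Y}$. By Theorem \ref{comparison} it comes from $\h^0(U,\CO_X(E))\subset\Rat(X)$ for some $U$.
\end{proof}

\begin{rem}
The bound is optimal for every $d\ge1$, by the quotient construction of \cite{H1}, \cite{H2}. Let $\iota$ be a linear involution of $P=\PP^{2d+1}$ that exchanges two disjoint $d$-planes $L$ and $L'$. The map $P\to P/\iota$ is \'etale near $L$ and embeds $L$. Let $X$ be a projective resolution of $P/\iota$ which is an isomorphism over the smooth locus, and let $Y\subset X$ be the image of $L$. Then $N_Y=\CO(1)^{\oplus(d+1)}$ and $X_{/Y}\cong P_{/L}$. So $\Rat(X_{/Y})$ contains $\Rat(P)$, which has degree two over $\Rat(X)$.
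\end{rem}

\begin{thm}\label{connected}
Let $Y$ be an lci subscheme with ample normal bundle which is G3 in $X$. Let $Z$ be a connected lci subscheme with nef normal bundle. If $\dim Y+\dim Z>n$, then $Y\cap Z$ is nonempty and connected.
\end{thm}

\begin{proof}
Put $K=K(\CO_{X_{/Y}})$ and $\CA=\CH^0(K)$. Then $\CA$ is a quasi-coherent subalgebra of the flat $\CO_X$-algebra $K^0$, so it is torsion-free. By Lemma \ref{model}(2),
\[
\h^0(X,\CA(a))=\h^0(X_{/Y},\CO_{X_{/Y}}(a)).
\]
Since $Y$ is G3, each element $f$ of this space satisfies $sf=s'$ for some global sections $s\ne0$ and $s'$ of twists of $\CO_X$. The global sections of the twists of $\CA$ generate $\CA$, and $\CA\ne0$. It follows that $\CO_X\to\CA$ is bijective at the generic point. Therefore $\CA$ is a subalgebra of the constant sheaf $\Rat(X)$.

As $C$ ranges over the coherent subcomplexes of $K$, the module $\CG=\CH^0(C)$ ranges over the coherent submodules of $\CA$, and $\h^0(X,\Lambda_ZC)=\h^0(X_{/Z},\CG_{/Z})$. The codimension $c$ of $Z$ satisfies $0<d-c$. So Theorem \ref{approx} with $\CE=\CO_X$, together with Lemma \ref{model}(3), gives a bijection
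\begin{equation}\label{ringiso}
B:=\varinjlim_{\CG\subset\CA}\h^0(X_{/Z},\CG_{/Z})\lto\h^0\bigl(X_{/Y\cap Z},\CO_{X_{/Y\cap Z}}\bigr).
\end{equation}
The products $\CG\otimes\CG'\to\CG\CG'\subset\CA$ make $B$ a ring. The map (\ref{ringiso}) is a ring homomorphism, because it is induced by the inclusion of algebras $\CA\subset K^0$.

Each $\CG$ is contained in $\CO_X(E)$ for some effective divisor $E$, and completion is exact on coherent modules. Hence $B$ is a subring of $\Rat(X_{/Z})$, which is a field by \ref{formal}(1). So the target of (\ref{ringiso}) is a nonzero ring without nontrivial idempotents.
\end{proof}

\begin{cor}\label{fh}
Let $Y$ and $Z$ be connected lci subschemes of $X$ with ample normal bundles. If $\dim Y+\dim Z>n$, then $Y\cap Z$ is nonempty and connected.
\end{cor}

\begin{proof}
We may assume $\dim Y\ge\dim Z$. Then $2\dim Y>n$, and Theorems \ref{g3} and \ref{connected} apply.
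\end{proof}

\section{Theorems of Barth type}\label{sec5}

In this section $k=\CC$. We keep the hypotheses on $Y$ made in Section \ref{sec3}. Cohomology with constant coefficients refers to the classical topology.

\begin{thm}\label{barth}
The map $\varinjlim_U\h^i(U,\QQ)\to\h^i(Y,\QQ)$ is bijective for $i\le r$ and injective for $i=r+1$. Moreover, the restriction $\alpha^i\colon\h^i(X,\QQ)\to\h^i(Y,\QQ)$ has the following properties.
\begin{enumerate}
\item It is surjective for $i\le r$.
\item For $i\le r+1$, its kernel consists of the classes supported on Zariski closed subsets disjoint from $Y$.
\item If $Y$ meets every closed subvariety of dimension $n-d$, then $\alpha^i$ is bijective for $i\le r$ and injective for $i=r+1$.
\item If $Y$ is smooth, then $\h^0(X,\Omega^i_X)\to\h^0(Y,\Omega^i_Y)$ is bijective for $i\le r$ and injective for $i=r+1$.
\end{enumerate}
\end{thm}

\begin{proof}
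The comparison theorem for algebraic de Rham cohomology \cite[Chapter IV, Theorem 1.1]{H3} gives isomorphisms, compatible with restriction,
\[
\h^i(U,\CC)\cong\h^i(U,\Omega^\bullet_X),\qquad \h^i(Y,\CC)\cong\h^i(X_{/Y},(\Omega^\bullet_X)_{/Y}).
\]
On the first pages of the Hodge to de Rham spectral sequences, restriction induces the maps $\varinjlim_U\h^q(U,\Omega^p_X)\to\h^q(X_{/Y},(\Omega^p_X)_{/Y})$. The first assertion now follows from Theorem \ref{comparison} and from \ref{ss} with $e=r+1$.

(1) Since $Y$ is proper and $X$ is a smooth compactification of $U$, the groups $\h^i(X,\QQ)$ and $\h^i(U,\QQ)$ have the same image in $\h^i(Y,\QQ)$ \cite[Proposition 8.2.6]{D}.

(2) By the first assertion, a class lies in the kernel if and only if it vanishes on some $U$.

(3) Here $X\smallsetminus U$ has codimension at least $d+1$. So it supports no cohomology in degrees $\le2d+1$, while $r+1\le d$.

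(4) Surjectivity follows from (1) and the Hodge decomposition. A class supported on a proper closed subset is a sum of Gysin images from resolutions of its components \cite[Corollaire 8.2.8]{D}. Such a class has no component of type $(i,0)$, so injectivity follows from (2).
\end{proof}

For $X=\PP^n$, part (3) is the theorem of Barth \cite{B} and Ogus \cite{Og}.

\begin{parraf}\label{xcirc}
Assume $r\ge0$. Then only finitely many prime divisors of $X$ are disjoint from $Y$. Indeed, let $U$ be the complement of $m$ of them. The group $\h^1(U,\QQ)$ injects into the first cohomology of every smaller nonempty Zariski open subset. By Theorem \ref{barth} it therefore injects into $\h^1(Y,\QQ)$. The exact sequence
\[
\h^1(U,\QQ)\to\QQ^m\to\h^2(X,\QQ)
\]
gives $m\le b_1(Y)+b_2(X)$.

We denote by $X^\circ$ the complement of all these divisors. For every $U\subset X^\circ$, the set $X^\circ\smallsetminus U$ has codimension at least two.
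\end{parraf}

\begin{propo}\label{pi1}
The map $\pi_1^{\et}(Y)\to\pi_1^{\et}(X^\circ)$ is surjective if $r\ge0$, and bijective if $r\ge1$. If $r\ge0$ and $Y$ is smooth, the map of topological fundamental groups $\pi_1(Y)\to\pi_1(X)$ is surjective.
\end{propo}

\begin{proof}
Let $f\colon X'\to X^\circ$ be a connected finite \'etale covering. Apply Theorem \ref{comparison} to $f_*\CO_{X'}$ with $i=0$. It shows that the formal functions on $X'$ along $f^{-1}(Y)$ form a subring of the function field of $X'$. So $f^{-1}(Y)$ is connected, which proves surjectivity.

Let $r\ge1$. A finite \'etale covering of $Y$ extends uniquely to $X_{/Y}$, where it is given by a locally free algebra. By Theorem \ref{leff} and Corollary \ref{lef}, the underlying bundle, the multiplication and the unit extend to some $U\subset X^\circ$. After shrinking $U$, the algebra axioms hold and the discriminant is invertible. By \ref{xcirc} and Zariski--Nagata purity \cite[Expos\'e X]{SGA2}, the resulting finite \'etale covering of $U$ extends to $X^\circ$. Thus every finite \'etale covering of $Y$ comes from $X^\circ$, which proves injectivity.

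Finally, if $Y$ is smooth, the image of $\pi_1(Y)$ in $\pi_1(X)$ has finite index, by the theorem of Napier and Ramachandran \cite{NR}. It therefore defines a connected finite \'etale covering of $X$ with a section over $Y$. By the first part the preimage of $Y$ is connected, so the covering has degree one.
\end{proof}

\begin{propo}\label{pic}
Assume that $Y$ is smooth. The map $\Pic(X^\circ)\to\Pic(Y)$ is injective if $r\ge1$, and bijective if $r\ge2$.
\end{propo}

\begin{proof}
Let $r\ge1$. By Theorem \ref{barth}(4), the map $\Pic^0(X)\to\Pic^0(Y)$ is an isogeny. Every line bundle on an open subset of $X$ extends to $X$.

Let $\CM$ be a line bundle on $X$ which is trivial on $Y$. By Theorem \ref{barth}(2), its rational Chern class is a combination of the classes of the components of $X\smallsetminus X^\circ$. So there are $m>0$ and a divisor $E$ supported on $X\smallsetminus X^\circ$ such that $\CM^{m}(E)$ lies in $\Pic^0(X)$. This bundle is trivial on $Y$, hence it has finite order. Thus $\CM|_{X^\circ}$ has finite order, and it is associated to a $\mu_l$-torsor on $X^\circ$ for some $l$. The torsor is trivial on $Y$, because $\CM|_Y$ is trivial and $\h^0(Y,\CO_Y)=\CC$. By Proposition \ref{pi1} it is trivial, and so is $\CM|_{X^\circ}$.

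Now let $r\ge2$ and $\CL\in\Pic(Y)$. The map $\alpha^2$ is a surjection of polarizable rational Hodge structures, so it is surjective on Hodge classes. By the Lefschetz theorem on $(1,1)$-classes and the surjectivity on $\Pic^0$, a positive power of $\CL$ extends to $X$. Put $\widehat\CI=\CI_Y\CO_{X_{/Y}}$ and consider the exact sequence
\[
\Pic(X_{/Y})\lto\Pic(Y)\lto\h^2(X_{/Y},1+\widehat\CI).
\]
The logarithm identifies $1+\widehat\CI$ with $\widehat\CI$, so the last group is torsion-free. The image of $\CL$ in it is torsion, hence zero. Therefore $\CL$ extends to $X_{/Y}$. By Theorem \ref{leff} it extends to some $U$, and then to $X$.
\end{proof}

\begin{rem}
The familiar examples in projective space show that these ranges cannot be enlarged. A smooth plane cubic has $r=0$, and its nontrivial connected \'etale coverings extend to no Zariski neighborhood. So Theorem \ref{leff} fails for it. The Segre threefold $\PP^1\times\PP^2\subset\PP^5$ has $r=1$, and restriction is surjective neither on $\h^2$ nor on $\Pic$.

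In Sections \ref{sec1}--\ref{sec3} the characteristic was used to identify the dual of $\Sym^m(N^\vee)$ with $\Sym^mN$. We make no claim in positive characteristic.
\end{rem}

\end{document}
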